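\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cs}{\C^{\times}}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\cdh}{\mathrm{cdh}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
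\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Symplectic embeddings into quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Ado's theorem for symplectic singularities. Every affine symplectic singularity with exact symplectic form, and in particular every conical one, is a closed symplectic subvariety of the nilpotent cone of some $\gl_r$, and also of some symmetric power of the plane. The projective symplectic resolutions of these singularities are precisely the closed symplectic submanifolds of the Hilbert schemes of points in the plane, and also precisely those of the cotangent bundles of partial flag varieties of type $A$. We deduce that a symplectic form satisfies Beauville's extension condition if and only if it locally becomes a K\"ahler differential on a finite cover.
\end{abstract}

\subjclass[2020]{14J42; 14C05, 16G20, 17B08, 19D35}
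\keywords{symplectic singularity, symplectic resolution, quiver variety, Hilbert scheme}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Symplectic singularities \cite{Beauville} and their resolutions are the setting for a large part of geometric representation theory. The known examples come from rather different sources: nilpotent orbits and Slodowy slices, finite quotients, Hamiltonian reductions, and Coulomb branches; see \cite{Kamnitzer}. Among the best understood are Nakajima's quiver varieties \cite{Nak1994}. Bellamy and Schedler \cite{BS} proved that these are symplectic singularities and determined which of them have symplectic resolutions. They also found resolutions that do not appear to be quiver varieties themselves.

Much less is known about an arbitrary symplectic singularity. Odaka \cite{Odaka}, completing work of Namikawa--Odaka and Xu--Zhuang, has shown that it is analytically a cone. There are classifications under strong additional hypotheses, such as \cite{Namikawa,LiLi}. However, we know of no concrete construction that has been shown to produce all symplectic singularities, or all symplectic resolutions.

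This article gives one, in the form of a converse to the theorem of Bellamy and Schedler. Locally, every symplectic singularity is a symplectic subvariety of a quiver variety. The same holds globally for conical singularities and for their projective symplectic resolutions. Moreover, each of the following two classical families suffices on its own:
\begin{itemize}
\item[(a)] nilpotent cones and cotangent bundles of partial flag varieties, both of type $A$;
\item[(b)] symmetric powers and Hilbert schemes of the plane.
\end{itemize}
These are quiver varieties for framed quivers of type $A$ and for the framed Jordan quiver, respectively \cite{Nak1994,NakBook}. They therefore play the role that $\gl_r$ plays for Lie algebras and that projective space plays for projective manifolds.

\subsection{Symplectic singularities}
A \emph{symplectic singularity} is a normal variety $X$ with a symplectic form $\omega$ on its smooth locus that extends to a regular $2$-form on a resolution of singularities. Such a variety has rational singularities \cite{Beauville}. We call $\omega$ \emph{exact} if $\omega=d\eta$ for a regular $1$-form $\eta$ on the smooth locus. We call $X$ \emph{conical of weight $\ell$} if $X=\Spec R$, where $R=\bigoplus_{i\ge0}R_i$ and $R_0=\C$, and $\omega$ is homogeneous of weight $\ell>0$. In this case $\omega$ is exact: if $E$ is the Euler vector field, then $\omega=d(\iota_E\omega/\ell)$.

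Let $\NN_r\subset\gl_r$ be the nilpotent cone with its Kirillov--Kostant form, and let $S^N\C^2$ be the $N$th symmetric power of the plane with its standard form. Forms on these varieties can be pulled back along any morphism from a smooth variety, even if the image lies in the singular locus; see Section \ref{sec:reflexive}. A morphism from $X$ to one of them is \emph{symplectic} if the pull-back of the symplectic form to the smooth locus of $X$ is $\omega$. Concretely, a dense open subset of $X$ maps to a single symplectic leaf, and the form on that leaf pulls back to $\omega$.

A \emph{Kazhdan action of weight $\ell$} is an action of $\Cs$ on $\gl_r$ of the form
\begin{equation}\label{eq:kazhdan}
s\cdot x=s^{\ell}\,\gamma(s)\,x\,\gamma(s)^{-1},
\end{equation}
where $\gamma$ is a cocharacter of $\GL_r$. Actions of this kind are familiar from Slodowy slices.

\begin{thm}\label{thm:sing}
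Let $X$ be an affine symplectic singularity with exact symplectic form.
\begin{enumerate}
\item[(a)] There is a closed symplectic embedding $X\hookrightarrow\NN_r$ for some $r$. If $X$ is conical of weight $\ell$, it can be chosen equivariant for a Kazhdan action of weight $\ell$.
\item[(b)] There is a closed symplectic embedding $X\hookrightarrow S^N\C^2$ for some $N$.
\end{enumerate}
\end{thm}

We do not assume that $X$ has a symplectic resolution. Exactness is necessary, since the forms on the two targets are exact. It is also necessary to allow singular targets. For instance, every K\"ahler $2$-form on $\C^2/\{\pm1\}$ vanishes at the origin when pulled back to $\C^2$, so this surface has no symplectic morphism to a smooth variety. (Throughout, a \emph{K\"ahler form} means a section of an exterior power of the sheaf of K\"ahler differentials.)

\subsection{Symplectic resolutions}
If $\Fl$ is a variety of partial flags $0=F_0\subset F_1\subset\dots\subset F_k=\C^r$, then
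\[
T^*\Fl=\{(F,x)\in\Fl\times\gl_r \mid xF_i\subset F_{i-1}\text{ for all } i\}.
\]
The action \eqref{eq:kazhdan} lifts to $T^*\Fl$, with $\gamma$ acting on the flag. Our main theorem is the following.

\begin{thm}\label{thm:res}
For a smooth symplectic variety $(Y,\omega)$, the following are equivalent.
\begin{enumerate}
\item[(a)] The form $\omega$ is exact, and $Y$ is a projective symplectic resolution of a normal affine variety $X$.
\item[(b)] $Y$ is a closed symplectic subvariety of $T^*\Fl$ for some partial flag variety $\Fl$ of type $A$.
\item[(c)] $Y$ is a closed symplectic subvariety of $\Hilb^N\C^2$ for some $N$.
\end{enumerate}
The embeddings can be chosen to lie over closed symplectic embeddings $X\hookrightarrow\NN_r$ and $X\hookrightarrow S^N\C^2$. If $X$ is conical and $Y\to X$ is $\Cs$-equivariant, then the embedding in \textup{(b)} can be chosen equivariant for a Kazhdan action.
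\end{thm}

Thus every conical symplectic resolution is a restriction of a partial Springer map of type $A$, and also a restriction of the Hilbert--Chow morphism.

\subsection{Beauville's condition}
No exactness hypothesis is needed locally. We obtain two descriptions of symplectic singularities that do not refer to a resolution of singularities.

\begin{thm}\label{thm:local}
Let $X$ be a normal variety with a symplectic form $\omega$ on its smooth locus. The following are equivalent.
\begin{enumerate}
\item[(a)] $(X,\omega)$ is a symplectic singularity.
\item[(b)] Every point has an analytic neighborhood with a holomorphic, locally closed, symplectic embedding into some $\NN_r$.
\item[(c)] For every affine open $U\subset X$ there is a finite surjective morphism $U'\to U$ from a normal variety such that $\omega$ agrees, at the generic point of $U'$, with a K\"ahler $2$-form on $U'$.
\end{enumerate}
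\end{thm}

\subsection{One-forms on rational singularities}
All of the above results follow from a statement in which no symplectic form appears. Write $\Omega^{[p]}(X)$ for the space of regular $p$-forms on the smooth locus of $X$. The Liouville form on the Springer resolution defines an element $\lambda\in\Omega^{[1]}(\NN_r)$. A nilpotent matrix $x$ over $R$ is a morphism $\Spec R\to\NN_r$, and we write $\lambda(x):=x^*\lambda$. When $R$ is graded, we say that $x$ is \emph{homogeneous of degree $\ell$} if there are integers $d_i$ with $x_{ij}\in R_{\ell+d_i-d_j}$ for all $i,j$. This means that $x$ is equivariant for \eqref{eq:kazhdan} with $\gamma(s)=\diag(s^{d_i})$.

\begin{thm}\label{thm:forms}
Let $X=\Spec R$ be an affine variety with rational singularities, and let $\eta\in\Omega^{[1]}(X)$.
\begin{enumerate}
\item[(a)] There is a nilpotent matrix $x$ over $R$ with $\lambda(x)=\eta$.
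\item[(b)] If $R=\bigoplus_{i\ge0}R_i$ with $R_0=\C$, and $\eta$ has weight $\ell>0$, then $x$ can be chosen homogeneous of degree $\ell$.
\item[(c)] There are regular functions $f_i,g_i$ on a finite cover of $X$ such that $\eta=\sum_i f_i\,dg_i$.
\end{enumerate}
\end{thm}

The matrix $x$ comes from algebraic $K$-theory. A theorem of Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW} implies that $\Omega^{[1]}(X)$, modulo K\"ahler forms, is naturally a summand of Bass's group $NK_1(R)$. The elements of this group are represented by nilpotent matrices. By considering the universal nilpotent matrix, we show that the projection onto the summand is expressed by Liouville forms. A residue calculation then turns a nilpotent matrix into a family of zero-cycles in the plane.

\subsection{Applications to quiver varieties}
For a quiver $Q$ and a dimension vector $\alpha$, the affine quiver variety $\mathfrak{M}_0(\alpha,0)$ is a symplectic singularity by \cite[Theorem 1.2]{BS}, and it is conical of weight two. Theorems \ref{thm:sing} and \ref{thm:res} therefore give:

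\begin{cor}\label{cor:quiver}
For every $Q$ and $\alpha$, the variety $\mathfrak{M}_0(\alpha,0)$ is a closed symplectic subvariety of some $\NN_r$ and of some $S^N\C^2$. Each of its projective symplectic resolutions is a closed symplectic subvariety of some $T^*\Fl$ and of some $\Hilb^N\C^2$.
\end{cor}

This includes wild quivers, the varieties shown in \cite{BS} to have no symplectic resolution, and the resolutions of O'Grady type that are constructed there by blowing up.

\begin{remark}
Our embeddings are not canonical, and the proof gives no bound on $r$ or $N$. We do not claim that they preserve hyperk\"ahler metrics, nor that the embeddings into $S^N\C^2$ and $\Hilb^N\C^2$ are equivariant.
\end{remark}

\subsection{Other related work}
The model for Theorem \ref{thm:sing}(a) is the realization of du Val singularities as slices in nilpotent cones, due to Brieskorn and Slodowy \cite{Slodowy}. Maffei \cite{Maffei} identified the quiver varieties of type $A$ with Slodowy varieties in $T^*\Fl$, which gives Theorem \ref{thm:res}(b) for those varieties. Like the inclusion of a slice, our embeddings are generally not Poisson morphisms. Poisson embeddings into duals of Lie algebras are far more restrictive; compare Namikawa's characterization of nilpotent orbit closures \cite{Namikawa}.

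Theorem \ref{thm:res} can be viewed as an algebraic counterpart of the embedding theorem of Gromov and Tischler \cite{Tischler} for closed integral symplectic manifolds. Forms induced by families of zero-cycles on a surface go back to Mumford \cite{Mumford}. Voisin's conjecture on surface decompositions \cite{Voisin} asks for a related structure on projective hyperk\"ahler manifolds.

Besides \cite{CHWW}, the proofs rely on the extension theorem of Kebekus and Schnell \cite{KS}. Section \ref{sec:flags} refines the d\'evissage by which one proves that the Nil group of a regular ring vanishes \cite[Chapter XII]{Bass}. The coordinates in Section \ref{sec:residue} are the separated variables of the theory of integrable systems \cite{AHH,Sklyanin}. Section \ref{sec:hilb} uses ideals lying between consecutive powers of a fixed ideal, as in Iarrobino's work \cite{Iarrobino}.

\subsection{Notation and proof of the main results}
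Varieties are irreducible, reduced and quasi-projective over $\C$. Differentials are taken over $\C$ unless indicated otherwise. The results above are proved in the following places.
\begin{center}
\begin{tabular}{lcl}
Theorem \ref{thm:sing} & : & Sections \ref{sec:singa} and \ref{sec:singb} \\
Theorem \ref{thm:res} & : & Section \ref{sec:respf} \\
Theorem \ref{thm:local} & : & Section \ref{sec:localpf} \\
Theorem \ref{thm:forms} & : & Sections \ref{sec:formsab} and \ref{sec:formsc}
\end{tabular}
\end{center}

\section{The Liouville form of a nilpotent matrix}\label{sec:liouville}

In this section we collect the rules for computing $\lambda(x)$.

\subsection{Reflexive forms}\label{sec:reflexive}
The following theorem was proved earlier for klt varieties; see \cite{Kebekus}.

\begin{thm}[\cite{KS}]\label{thm:KS}
Let $X$ and $X'$ be varieties, or reduced complex spaces, with rational singularities.
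\begin{enumerate}
\item[(a)] Every element of $\Omega^{[p]}(X)$ extends to a regular form on every resolution of $X$.
\item[(b)] Every morphism $\phi\colon X'\to X$ induces an $\OO$-linear pull-back $\phi^*\colon\Omega^{[p]}(X)\to\Omega^{[p]}(X')$. It is functorial and compatible with the pull-back of K\"ahler forms.
\end{enumerate}
\end{thm}

To compute $\phi^*$, choose a smooth $X''$ dominating $X'$ such that $X''\to X$ lifts to a resolution of $X$. A form on $X'$ is determined by its image on $X''$, and there $\phi^*$ is an ordinary pull-back from the resolution. Hence $\phi^*$ commutes with $d$, and it is the only functorial pull-back extending the usual one for smooth varieties. The theorem applies to $\NN_r$ and $S^N\C^2$, since these are symplectic singularities.

\subsection{The Liouville form}
The Liouville form of $T^*\Fl$ takes the value $\tr(x\xi)$ on a tangent vector at $(F,x)$ whose projection to $\Fl$ is induced by $\xi\in\gl_r$. For the variety of complete flags, $T^*\Fl\to\NN_r$ is a resolution, so the Liouville form is the pull-back of a unique $\lambda\in\Omega^{[1]}(\NN_r)$.

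Let $K$ be an algebraic extension of the function field of a variety. A nilpotent matrix $x$ over $K$ is defined on some smooth variety whose function field lies in $K$, and so it determines $\lambda(x)\in\Omega^1_K$. Choose $h\in\GL_r(K)$ such that $h^{-1}xh$ is strictly upper triangular. The columns of $h$ define a flag, which lifts $x$ to the Springer resolution. By functoriality,
\begin{equation}\label{eq:lambda}
\lambda(x)=\tr\left(x\,dh\,h^{-1}\right).
\end{equation}
In particular, the right-hand side does not depend on $h$.

Since a partial flag can be refined to a complete one, \eqref{eq:lambda} shows that $\lambda$ pulls back to the Liouville form on $T^*\Fl$ for every partial flag variety. It also shows that, on each nilpotent orbit, $\lambda$ sends the tangent vector $[\xi,x]$ to $\tr(x\xi)$. Thus $d\lambda$ restricts to the Kirillov--Kostant form on every orbit; this fixes our sign convention for that form.

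\begin{lem}\label{lem:rules}
Let $x$ be a nilpotent matrix over $K$, and let $f,g\in K$.
\begin{enumerate}
\item[(a)] We have $\lambda(fx)=f\lambda(x)$. If $x$ is constant or strictly triangular, then $\lambda(x)=0$.
\item[(b)] If $x$ is block triangular with diagonal blocks $x_i$, then $\lambda(x)=\sum_i\lambda(x_i)$.
\item[(c)] If $a\in\GL_r(K)$, then $\lambda(x)-\lambda(a^{-1}xa)=\tr(x\,da\,a^{-1})$.
\item[(d)] The matrix $n(f,g):=f\left(\begin{smallmatrix}-g&1\\-g^2&g\end{smallmatrix}\right)$ is nilpotent, and $\lambda(n(f,g))=f\,dg$.
\end{enumerate}
\end{lem}

\begin{proof}
All parts follow from \eqref{eq:lambda}. For (a), the same $h$ works for $x$ and $fx$, and in the two special cases $h$ can be chosen constant. For (b), take $h$ block diagonal, up to a permutation of its columns. For (c), use $a^{-1}h$ for the matrix $a^{-1}xa$. For (d), take $h=\left(\begin{smallmatrix}1&0\\ g&1\end{smallmatrix}\right)$.
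\end{proof}

\begin{example}
On $\C^2/\{\pm1\}$, the form $p\,dq-q\,dp$ is not K\"ahler. It equals $\lambda(x)$ for the regular matrix
\[
x=n(p^2,q/p)=\begin{pmatrix}-pq&p^2\\-q^2&pq\end{pmatrix}.
\]
This is the form behind Srinivas's theorem \cite{Srinivas} that the quadric cone has non-zero $SK_1$.
\end{example}

\subsection{Invariant forms}
Let $\mathbf{x}$ denote the tautological matrix over $\C[\NN_r]$.

\begin{lem}\label{lem:invariant}
The space $\Omega^{[1]}(\NN_r)^{\GL_r}$ is spanned by the forms $\lambda(\mathbf{x}^m)$, $1\le m\le r-1$.
\end{lem}

\begin{proof}
An invariant form is determined by its value at a regular nilpotent element $e$. This value is $[\xi,e]\mapsto\tr(c\xi)$ for a unique $c\in\gl_r$. Taking $\xi=1$ gives $\tr c=0$. Invariance under $1+e$, which fixes $e$, shows that $c$ commutes with $e$. Hence $c$ is a polynomial in $e$ with zero constant term. A matrix that triangularizes $\mathbf{x}$ also triangularizes $\mathbf{x}^m$, so by \eqref{eq:lambda} the form $\lambda(\mathbf{x}^m)$ corresponds to $c=e^m$.
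\end{proof}

\section{Nilpotent matrices from $K$-theory}\label{sec:K}

In this section we construct the embedding into the nilpotent cone. For an affine variety $X=\Spec R$ with rational singularities, set
\[
\mc{Q}(R):=\coker\left(\Omega^1_{R}\to\Omega^{[1]}(X)\right).
\]
By Theorem \ref{thm:KS}, this is a functor for all homomorphisms between such $\C$-algebras.

\subsection{The group $NK_1$}
Recall that $NK_1(R)$ is the kernel of the map $K_1(R[t])\to K_1(R)$ given by $t\mapsto0$. For $f\in R$, the substitution $t\mapsto ft$ induces an endomorphism $\langle f\rangle$ of $NK_1(R)$. We need the following part of the computation of Bass's groups in \cite{CHWW}.

\begin{thm}[{\cite[Theorem 0.1]{CHWW}}]\label{thm:CHWW}
Let $R$ be a commutative $\Q$-algebra. There is a natural decomposition
\[
NK_1(R)\cong TK_1(R)\otimes_{\Q}t\Q[t],
\]
where $TK_1(R)$ is an $R$-module and $\langle f\rangle$ acts on $TK_1(R)\otimes t$ as multiplication by $f$. The module $TK_1(R)$ has a natural direct summand
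\[
TK_1^{(2)}(R)\cong\coker\left(\Omega^1_{R/\Q}\to H^0_{\cdh}(\Spec R,\Omega^1_{/\Q})\right).
\]
\end{thm}

\begin{cor}\label{cor:summand}
For affine varieties $\Spec R$ with rational singularities, there are natural homomorphisms
\[
\varepsilon\colon\mc{Q}(R)\to NK_1(R),\qquad \nu\colon NK_1(R)\to\mc{Q}(R)
\]
such that $\nu\circ\varepsilon=\mathrm{id}$ and $\varepsilon(f\eta)=\langle f\rangle\,\varepsilon(\eta)$ for $f\in R$.
\end{cor}

\begin{proof}
It suffices to identify $TK_1^{(2)}(R)$ with $\mc{Q}(R)$. Let $X=\Spec R$. Every variety is cdh-locally smooth, so there is an exact sequence of cdh sheaves
\[
0\to\Omega^1_{\C/\Q}\otimes_{\C}\OO\to\Omega^1_{/\Q}\to\Omega^1_{/\C}\to0.
\]
The cdh cohomology of $\Omega^p_{/\C}$ is the hypercohomology of the Du Bois complex $\underline{\Omega}^p_X$, since both are computed by a smooth cubical hyperresolution. Rational singularities are Du Bois \cite{Kovacs}, and $X$ is affine. Hence $H^0_{\cdh}(X,\OO)=R$ and $H^1_{\cdh}(X,\OO)=0$. The group $\mathbb{H}^0(X,\underline{\Omega}^1_X)$ is the space of $h$-differentials \cite{HJ}, which for rational singularities is $\Omega^{[1]}(X)$ by \cite{KS}. This identification respects pull-backs, by the uniqueness noted after Theorem \ref{thm:KS}. We obtain a natural exact sequence
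\[
0\to\Omega^1_{\C/\Q}\otimes_\C R\to H^0_{\cdh}(X,\Omega^1_{/\Q})\to\Omega^{[1]}(X)\to0.
\]
The first term lies in the image of $\Omega^1_{R/\Q}$, and $\Omega^1_{R/\Q}$ surjects onto $\Omega^1_R$. The claim follows.
\end{proof}

The next lemma is Higman's linearization \cite[Chapter XII]{Bass}. We need its explicit form in order to keep track of degrees.

\begin{lem}\label{lem:higman}
Let $g=1-\sum_{j=1}^Dg_jt^j\in\GL_n(R[t])$. Let $x$ be the $D\times D$ block matrix with first row $(g_1,\dots,g_D)$, identity blocks just below the diagonal, and zeros elsewhere. Then $x$ is nilpotent and $[g]=[1-tx]$ in $K_1(R[t])$. If $R$ is graded and $g_j$ has entries in $R_j$ for all $j$, then $x$ is homogeneous of degree one.
\end{lem}

\begin{proof}
In $1-tx$, add $t$ times block column $j$ to block column $j-1$, successively for $j=D,\dots,2$. The result is block upper triangular with diagonal $(g,1,\dots,1)$. Thus $1-tx$ is invertible and has the same class as $g$. Its inverse $\sum_kt^kx^k$ is a polynomial, so $x$ is nilpotent. For the last statement, take $d_i=-j$ for the indices $i$ in the $j$th block.
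\end{proof}

Every element of $NK_1(R)$ is represented by a matrix $g$ with $g(0)=1$. It therefore has the form $[1-tx]$ with $x$ nilpotent.

\subsection{The universal nilpotent matrix}
The following proposition links $K$-theory to the Liouville form. Its proof uses nothing about $\nu$ except naturality.

\begin{prop}\label{prop:universal}
For each $r$ there are constants $c_1,\dots,c_{r-1}\in\C$ with the following property. For every affine variety $\Spec R$ with rational singularities and every nilpotent $r\times r$ matrix $x$ over $R$,
\[
\nu[1-tx]=\sum_{m=1}^{r-1}c_m\,\lambda(x^m)\quad\text{in }\mc{Q}(R).
\]
\end{prop}

\begin{proof}
Let $R=\C[\NN_r]$ and $x=\mathbf{x}$. An element of $\GL_r(\C)$ acts on $R$ by an automorphism that sends $\mathbf{x}$ to a conjugate matrix, so it fixes $[1-t\mathbf{x}]$. By naturality, $\nu[1-t\mathbf{x}]$ is an invariant element of $\mc{Q}(R)$. Since $\Omega^{[1]}(\NN_r)$ is a rational representation of the reductive group $\GL_r$, this element lifts to an invariant form. Lemma \ref{lem:invariant} gives the formula in this case. The general case follows by pulling back along $x\colon\Spec R\to\NN_r$.
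\end{proof}

\subsection{The proof of Theorem \ref{thm:forms}(a) and (b)}\label{sec:formsab}
Write $\varepsilon(\eta)=[1-tx]$ with $x$ nilpotent. By Corollary \ref{cor:summand} and Proposition \ref{prop:universal}, there are $f_i,g_i\in R$ such that
\[
\eta=\sum_mc_m\lambda(x^m)+\sum_if_i\,dg_i.
\]
By Lemma \ref{lem:rules}, this is the Liouville form of $\bigoplus_mc_mx^m\oplus\bigoplus_in(f_i,g_i)$. This proves (a).

Now suppose that $R$ is graded and that $\eta$ has weight $\ell>0$. Let $a\colon R\to R[u]$ be the homomorphism with $a(f)=u^if$ for $f\in R_i$. The variety $\Spec R[u]$ has rational singularities, and
\[
a(\eta)=u^\ell\eta+u^{\ell-1}\eta(E)\,du,
\]
where $E$ is the Euler vector field. The function $\eta(E)$ lies in $R$ by normality. Hence $a(\eta)=u^\ell\eta$ in $\mc{Q}(R[u])$. Applying $\varepsilon$ gives $[1-t\,a(x)]=[1-tu^\ell x]$ in $K_1(R[u,t])$, and setting $t=1$ gives
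\[
[1-a(x)]=[1-u^\ell x]\quad\text{in }K_1(R[u]).
\]
Let $x_0$ be the value of $a(x)$ at $u=0$. It is a nilpotent matrix over $\C$, so $[1-x_0]$ is trivial. The coefficient of $u^j$ in $(1-x_0)^{-1}(1-a(x))$ has entries in $R_j$. By Lemma \ref{lem:higman}, there is a nilpotent matrix $y$, homogeneous of degree one, such that
\begin{equation}\label{eq:homog}
[1-uy]=[1-u^\ell x]\quad\text{in }K_1(R[u]).
\end{equation}

Put $v=u^\ell$. Since $R[u]$ is free over $R[v]$ with basis $1,u,\dots,u^{\ell-1}$, restriction of scalars defines a homomorphism $K_1(R[u])\to K_1(R[v])$. It sends the right-hand side of \eqref{eq:homog} to $\ell\,[1-vx]$, where we write $K_1$ additively. For $\ell>1$, the matrix $1-uy$ becomes the block matrix with $1$ on the diagonal, $-y$ just below the diagonal, and $-vy$ in the upper right corner. Column operations as in Lemma \ref{lem:higman} show that its class is $[1-vy^\ell]$. This also holds trivially for $\ell=1$. Therefore
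\[
[1-vy^\ell]=\ell\,[1-vx]\quad\text{in }NK_1(R).
\]

Apply $\nu$, and use Proposition \ref{prop:universal} with the constants attached to the size of $y$. We obtain
\[
\ell\,\eta=\sum_mc_m\lambda(y^{\ell m})\quad\text{in }\mc{Q}(R).
\]
The module $\mc{Q}(R)$ is graded. The matrix $y^{\ell m}$ is homogeneous of degree $\ell m$, so $\lambda(y^{\ell m})$ has weight $\ell m$. Comparing the components of weight $\ell$ gives
\[
\eta=\lambda\left(\tfrac{c_1}{\ell}\,y^\ell\right)+\sum_if_i\,dg_i,
\]
with $f_i,g_i\in R$ homogeneous and $\deg f_i+\deg g_i=\ell$. Each $n(f_i,g_i)$ is homogeneous of degree $\ell$, with $d_1=0$ and $d_2=\deg g_i$. The direct sum of these matrices and $\frac{c_1}{\ell}y^\ell$ proves (b).

\subsection{The proof of Theorem \ref{thm:sing}(a)}\label{sec:singa}
Write $\omega=d\eta$, and choose $x$ with $\lambda(x)=\eta$. Let $h_1,\dots,h_n$ generate $R$ as an algebra, and replace $x$ by
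\begin{equation}\label{eq:blocks}
x\oplus\begin{pmatrix}0&h_1\\0&0\end{pmatrix}\oplus\dots\oplus\begin{pmatrix}0&h_n\\0&0\end{pmatrix}.
\end{equation}
By Lemma \ref{lem:rules}, this does not change $\lambda(x)$. The entries of $x$ now generate $R$, so $x\colon X\to\NN_r$ is a closed embedding, and $x^*d\lambda=\omega$. In the conical case, take $\eta=\iota_E\omega/\ell$, use Theorem \ref{thm:forms}(b), and choose the $h_j$ homogeneous. The $j$th new block is then homogeneous of degree $\ell$, with $d_1-d_2=\deg h_j-\ell$. So the embedding is equivariant.

\section{Invariant flags}\label{sec:flags}

A nilpotent matrix on a smooth variety need not strictly preserve any flag of subbundles, because its Jordan type can jump. In this section we show that it does so after adding constant Jordan blocks.

\subsection{Flagged modules}
Let $Y$ be a smooth variety, fix $k\ge1$, and put $\mc{B}=\OO_Y[t]/(t^k)$. In this section, a \emph{module} is a coherent sheaf of $\mc{B}$-modules.

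\begin{defn}
A module has \emph{level at most $p$} if it has a finite filtration by submodules whose successive quotients are killed by $t$ and locally have projective dimension at most $p$ over $\OO_Y$. A module of level zero is called \emph{flagged}.
\end{defn}

Thus a flagged module is a vector bundle with a flag of subbundles $\mc{F}_i$ such that $t\mc{F}_i\subset\mc{F}_{i-1}$. An extension of flagged modules is flagged. Since $Y$ is smooth, the filtration by powers of $t$ shows that every module has level at most $\dim Y$.

For a vector bundle $\mc{G}$, we call
\[
\mc{J}(\mc{G}):=\mc{H}om_{\OO_Y}(\mc{B},\mc{G})\cong\mc{B}\otimes_{\OO_Y}\mc{G}
\]
an \emph{induced} module. It is flagged, and the functor $\mc{J}$ is exact. Duality over $\OO_Y$ preserves both flagged modules and induced modules.

\begin{lem}\label{lem:syzygy}
\begin{enumerate}
\item[(a)] A module of level at most $p$ is the quotient of an induced module by a submodule of level at most $\max(p-1,0)$.
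\item[(b)] A flagged module embeds in an induced module with flagged quotient.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0=\mc{C}_0\subset\dots\subset\mc{C}_n=\mc{C}$ be a filtration as in the definition. Choose vector bundles $\mc{G}_i$ and $\OO_Y$-linear surjections $\mc{G}_i\to\mc{C}_i$. They induce a map $\bigoplus_i\mc{B}\otimes\mc{G}_i\to\mc{C}$. If the source is filtered by partial sums, this map is filtered and is surjective on each graded piece. Its kernel therefore has a filtration with quotients
\[
\ker\left(\mc{B}\otimes\mc{G}_i\to\mc{C}_i/\mc{C}_{i-1}\right).
\]
This module contains the flagged module $t\mc{B}\otimes\mc{G}_i$, with quotient $\ker(\mc{G}_i\to\mc{C}_i/\mc{C}_{i-1})$. The latter is killed by $t$ and has projective dimension at most $\max(p-1,0)$. This proves (a). For (b), apply (a) with $p=0$ to the dual module, and dualize.
\end{proof}

\begin{prop}\label{prop:flag}
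Let $\mc{V}$ be a module that is locally free over $\OO_Y$. Then $\mc{V}\oplus(\mc{B}\otimes_\C W)$ is flagged for some finite-dimensional vector space $W$. If $\Cs$ acts on $Y$ and $\mc{V}$ is equivariant, with $t$ of weight $\ell$, then $W$ can be taken to be a representation of $\Cs$ and the flag to be equivariant.
\end{prop}

\begin{proof}
We first show, by induction on the level, that $\mc{V}\oplus\mc{J}(\mc{G})$ is flagged for some vector bundle $\mc{G}$. In level zero there is nothing to prove. Otherwise Lemma \ref{lem:syzygy}(a) gives an exact sequence
\[
0\to\mc{K}\to\mc{P}\to\mc{V}\to0,
\]
where $\mc{P}$ is induced, and $\mc{K}$ has smaller level and is locally free over $\OO_Y$. After adding the same induced module to $\mc{K}$ and $\mc{P}$, we may assume by induction that $\mc{K}$ is flagged.

By Lemma \ref{lem:syzygy}(b), $\mc{K}$ embeds in some $\mc{J}(\mc{G}_1)$ with flagged quotient. Let $\mc{P}'$ be the pushout of $\mc{P}$ and $\mc{J}(\mc{G}_1)$ along $\mc{K}$. It contains $\mc{P}$ with quotient $\mc{J}(\mc{G}_1)/\mc{K}$, so it is flagged. It also fits into an exact sequence
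\[
0\to\mc{J}(\mc{G}_1)\to\mc{P}'\to\mc{V}\to0.
\]
Push this sequence out, as a sequence of $\OO_Y$-modules, along the map $\mc{J}(\mc{G}_1)\to\mc{G}_1$ given by evaluation at $1$. We get an exact sequence of vector bundles $0\to\mc{G}_1\to\mc{G}\to\mc{V}\to0$ and an $\OO_Y$-linear map $\mc{P}'\to\mc{G}$. By adjunction, this gives a $\mc{B}$-linear map $\mc{P}'\to\mc{J}(\mc{G})$ extending the inclusion $\mc{J}(\mc{G}_1)\subset\mc{J}(\mc{G})$. The snake lemma now yields an exact sequence
\[
0\to\mc{P}'\to\mc{V}\oplus\mc{J}(\mc{G})\to\mc{J}(\mc{G}/\mc{G}_1)\to0.
\]
The outer terms are flagged, and hence so is the middle one. This completes the induction.

It remains to replace $\mc{G}$ by a trivial bundle. Choose a very ample line bundle $\mc{L}$ such that $\mc{G}^\vee\otimes\mc{L}$ is globally generated. Then $\mc{G}$ is a subbundle of some $\mc{G}'=\mc{L}^{\oplus b}$, and there is a surjection $\OO_Y\otimes W\to\mc{G}'$, with kernel $\mc{G}''$, say. The module $\mc{V}\oplus\mc{J}(\mc{G}')$ contains $\mc{V}\oplus\mc{J}(\mc{G})$ with quotient $\mc{J}(\mc{G}'/\mc{G})$, so it is flagged. In turn, $\mc{V}\oplus\mc{J}(\OO_Y\otimes W)$ surjects onto it with kernel $\mc{J}(\mc{G}'')$, so it is flagged too.

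If $\Cs$ acts, then a power of any ample line bundle on $Y$ is linearizable. Every surjection used above, including those in Lemma \ref{lem:syzygy}, can then be defined by homogeneous sections. The isomorphism $\mc{J}(\mc{G})\cong\mc{B}\otimes\mc{G}$ is equivariant after twisting by a character. So the whole proof applies to equivariant sheaves.
\end{proof}

\subsection{The embedding into $T^*\Fl$}

\begin{prop}\label{prop:springer}
Let $X$ be an affine symplectic singularity with exact form $\omega$, and let $\pi\colon Y\to X$ be a projective resolution. There is a closed embedding $Y\hookrightarrow T^*\Fl$, lying over a closed symplectic embedding of $X$ into a nilpotent cone, under which the symplectic form pulls back to $\pi^*\omega$. If $X$ is conical and $\pi$ is equivariant, then it can be chosen equivariant for a Kazhdan action.
\end{prop}

\begin{proof}
Let $x\colon X\hookrightarrow\NN_r$ be given by Theorem \ref{thm:sing}(a). Take $k=r$, and make $\mc{V}=\OO_Y^{r}$ into a module by letting $t$ act as $x$. Choose $W$ as in Proposition \ref{prop:flag}, with flag $\mc{F}_\bullet$. The bundle underlying $\mc{B}\otimes W$ is trivial, and $t$ acts on it by a constant nilpotent matrix $e$.

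Since $\pi$ is projective, there is a line subbundle $\mc{L}^{-1}\subset\OO_Y^{b+1}$ defining a closed embedding $Y\hookrightarrow X\times\PP^b$. On the trivial bundle $\OO_Y^{b+1}\oplus\mc{V}\oplus(\mc{B}\otimes W)$, consider the matrix $x'=0\oplus x\oplus e$ and the flag
\[
0\subset\mc{L}^{-1}\subset\OO_Y^{b+1}\subset\OO_Y^{b+1}\oplus\mc{F}_1\subset\OO_Y^{b+1}\oplus\mc{F}_2\subset\cdots,
\]
with repetitions omitted. The matrix $x'$ maps each step of the flag into the preceding one, so we obtain a morphism $Y\to T^*\Fl$. Recording only the matrix and the first step of the flag recovers the embedding of $Y$ in $X\times\PP^b$. Hence $Y\to T^*\Fl$ is a closed embedding. It lies over the closed embedding of $X$ defined by $x'$, and $\lambda(x')=\lambda(x)$ by Lemma \ref{lem:rules}. This gives the statement about forms. In the conical case, we choose $x$, $W$, $\mc{F}_\bullet$ and the embedding in $X\times\PP^b$ equivariantly.
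\end{proof}

\section{Symmetric powers and Hilbert schemes}\label{sec:sym}

Throughout this section, $X=\Spec R$ is an affine variety with rational singularities. Let $K$ be its function field, $\Kb$ an algebraic closure of $K$, and $R^+$ the integral closure of $R$ in $\Kb$.

\subsection{A residue formula}\label{sec:residue}
For matrices over $\Kb[z]$, we let $d$ act on the coefficients only. For a rational function $\varphi$ of $z$ with values in $\Omega^1_{\Kb}$, we write $\Res_c\varphi$ for the coefficient of $(z-c)^{-1}$ in its expansion at $c\in\Kb$.

\begin{lem}\label{lem:residue}
Let $L,L',P$ be $r\times r$ matrices over $\Kb[z]$ with $\det P\ne0$ and $LP=PL'$, and assume that $L(0)$ is nilpotent. Let $(z_j,w_j)$ be the joint eigenvalues, with multiplicity, of the commuting operators $z$ and $L$ on $\Kb[z]^r/P\Kb[z]^r$. Then
\begin{equation}\label{eq:residue}
\sum_{c\in\Kb}\Res_c\frac{\tr(L\,dP\,P^{-1})}{z}=\lambda(L(0))-\lambda(L'(0))-\sum_{z_j\ne0}w_j\frac{dz_j}{z_j}.
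\end{equation}
\end{lem}

\begin{proof}
The matrix $L'(0)$ is nilpotent because $L$ and $L'$ have the same characteristic polynomial. If $P(0)$ is invertible, then Lemma \ref{lem:rules}(c) shows that
\begin{equation}\label{eq:reszero}
\Res_0\frac{\tr(L\,dP\,P^{-1})}{z}=\lambda(L(0))-\lambda(L'(0)).
\end{equation}
This proves the lemma when $\det P$ is constant.

Suppose that $P=P_1P_2$, where $P_1$, $P_2$ and $L_1=P_1^{-1}LP_1$ are polynomial. Then
\[
\tr(L\,dP\,P^{-1})=\tr(L\,dP_1\,P_1^{-1})+\tr(L_1\,dP_2\,P_2^{-1}),
\]
and the right-hand side of \eqref{eq:residue} is additive in the same way.

If $\det P$ is not constant, then $\Kb[z]^r/P\Kb[z]^r$ has a one-dimensional quotient on which $z$ and $L$ act by scalars $c$ and $w$. The kernel of the map from $\Kb[z]^r$ to this quotient is $\{v\mid v(c)\in H\}$, where $H$ is a hyperplane stable under $L(c)$. Choose $h\in\GL_r(\Kb)$ whose first $r-1$ columns span $H$ and such that $h^{-1}L(c)h$ is upper triangular. Its last diagonal entry is $w$. The kernel just described is $L$-stable, contains $P\Kb[z]^r$, and is the image of
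\[
P_1=h\,\diag(1,\dots,1,z-c).
\]
So we have a factorization as above. By induction on $\deg\det P$, it suffices to treat $P=P_1$. In this case
\[
\tr(L\,dP\,P^{-1})=\tr(L\,dh\,h^{-1})-(h^{-1}Lh)_{rr}\,\frac{dc}{z-c}.
\]

If $c\ne0$, then the residue at $c$ in \eqref{eq:residue} is $-w\,dc/c$, and the residue at $0$ is given by \eqref{eq:reszero}. This proves the formula.

If $c=0$, then $dc=0$, and the left-hand side of \eqref{eq:residue} is $\tr(L(0)\,dh\,h^{-1})=\lambda(L(0))$. The matrix $L'$ is obtained from $h^{-1}Lh$ by multiplying the last column by $z$ and dividing the last row by $z$. Hence $L'(0)$ is block lower triangular, and its diagonal blocks are a strictly upper triangular matrix and the $1\times1$ zero matrix. By Lemma \ref{lem:rules}, $\lambda(L'(0))=0$, as required.
\end{proof}

\subsection{The proof of Theorem \ref{thm:forms}(c)}\label{sec:formsc}
By part (a), $\eta=\lambda(x)$ for a nilpotent $r\times r$ matrix $x$ over $R$. Let $e_1,\dots,e_r$ be the standard basis, and let $A$ be the matrix with $Ae_i=e_{i+1}$ for $i<r$ and $Ae_r=0$. Put
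\[
L=x+zA,\qquad P=\left(e_1,\ Le_1,\ \dots,\ L^{r-1}e_1\right).
\]
The column $L^ie_1$ has leading term $z^ie_{i+1}$, so $\det P\in R[z]$ is monic. By the Cayley--Hamilton theorem, $LP=PL'$, where $L'$ is the companion matrix of the characteristic polynomial of $L$. Since $x$ is nilpotent, $L'(0)=A$, and so $\lambda(L'(0))=0$.

The left-hand side of \eqref{eq:residue} is the constant term of the expansion of $\tr(L\,dP\,P^{-1})$ at $z=\infty$. As $\det P$ is monic, $P^{-1}$ has entries in $R(\!(z^{-1})\!)$. This constant term is therefore the image of a K\"ahler form $\kappa\in\Omega^1_R$. Thus
\[
\eta=\kappa+\sum_{z_j\ne0}w_j\frac{dz_j}{z_j}.
\]
Each $z_j$ is a root of $\det P$, so it lies in $R^+$. Each $w_j$ is an eigenvalue of $x+z_jA$, whose characteristic polynomial lies in $R^+[T]$ and is congruent to $T^r$ modulo $z_j$. Hence $w_j\in R^+$ and $w_j^r\in z_jR^+$. For $z_j\neq0$, choose $g_j\in R^+$ with $g_j^r=z_j$, and put $f_j=rw_j/g_j$. Then $f_j^r\in R^+$, so $f_j\in R^+$, and
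\[
w_j\frac{dz_j}{z_j}=f_j\,dg_j.
\]
The normalization of $X$ in the field generated by the $f_j$ and $g_j$ is the required cover.

\subsection{The proof of Theorem \ref{thm:sing}(b)}\label{sec:singb}
Let $p,q$ be coordinates on $\C^2$. The form $\sum_ip_i\,dq_i$ on $(\C^2)^N$ descends to $\beta\in\Omega^{[1]}(S^N\C^2)$, and $d\beta$ is the standard symplectic form.

By a \emph{cycle} we mean a finite formal sum $\Gamma=\sum_im_i\,(f_i,g_i)$, with $m_i\in\Z$ and $f_i,g_i\in R^+$, that is invariant under $\mathrm{Gal}(\Kb/K)$. Set
\[
\beta(\Gamma)=\sum_im_if_i\,dg_i,\qquad s_j(\Gamma)=\sum_im_i\,g_i^{\,j}.
\]
Since $R$ is normal, $s_j(\Gamma)\in R$. Suppose that $\Gamma$ is effective of degree $N$, and let $X'$ be the normalization of $X$ in a finite Galois extension containing its coordinates. The resulting morphism $X'\to(\C^2)^N\to S^N\C^2$ is Galois invariant. It descends to
\[
\phi_\Gamma\colon X\to S^N\C^2,
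\]
and $\phi_\Gamma^*\beta=\beta(\Gamma)$ by functoriality. The function $\sum_iq_i^j$ pulls back to $s_j(\Gamma)$. Therefore Theorem \ref{thm:sing}(b) follows from the next lemma, applied to a form $\eta$ with $d\eta=\omega$.

\begin{lem}\label{lem:cycle}
Let $\eta\in\Omega^{[1]}(X)$, and let $h_1,\dots,h_n$, with $n\ge1$, generate $R$. There is a non-zero effective cycle $\Gamma$ with $\beta(\Gamma)=\eta$ and $s_j(\Gamma)=h_j$ for $1\le j\le n$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:forms}(c), $\eta=\sum_if_i\,dg_i$ with $f_i,g_i\in R^+$. Choose a finite Galois extension of $K$ containing these elements, with group $G$. The cycle
\[
\sum_{\sigma\in G}\sum_i\left(\frac{\sigma f_i}{|G|},\ \sigma g_i\right)
\]
has form $\eta$. For $c\in R$, adding the $j$ points $(0,g)$ with $g^j=c$, counted with multiplicity, leaves $\beta$ and $s_1,\dots,s_{j-1}$ unchanged and adds $jc$ to $s_j$. Doing this successively for $j=1,\dots,n$, we can arrange that $s_j=h_j$.
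\end{proof}

\subsection{The embedding into the Hilbert scheme}\label{sec:hilb}
The symplectic form on $\Hilb^N\C^2$ is the pull-back of $d\beta$ along the Hilbert--Chow morphism.

\begin{prop}\label{prop:hilb}
Let $\pi\colon Y\to X$ be a projective resolution, and let $\eta\in\Omega^{[1]}(X)$. For some $N$, there is a closed embedding $\psi\colon Y\hookrightarrow\Hilb^N\C^2$ lying over a closed embedding $\phi\colon X\hookrightarrow S^N\C^2$ with $\phi^*\beta=\eta$.
\end{prop}

\begin{proof}
Choose $\Gamma=\sum_im_i(f_i,g_i)$ as in Lemma \ref{lem:cycle}. Define monic polynomials over $R$ by
\[
F(p)=\prod_i\left(p^{n+1}-f_i^{n+1}\right)^{m_i},\qquad G(q)=\prod_i\left(q^{n+1}-g_i^{n+1}\right)^{m_i}.
\]
Let $J=(F,G)\subset\OO_Y[p,q]$ and $\mc{A}=\OO_Y[p,q]/J$. This algebra is finite and free over $\OO_Y$.

A coherent $\OO_Y[p,q]$-module killed by a power of $J$ has a cycle, namely the sum of the joint eigenvalues of $p$ and $q$ on its geometric generic fibre. This cycle is additive in exact sequences and is unchanged by twisting with a line bundle on $Y$. The cycle $C$ of $\mc{A}$ is the sum of all pairs consisting of a root of $F$ and a root of $G$. It is invariant under multiplication of the second coordinate by $(n+1)$st roots of unity. Hence
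\begin{equation}\label{eq:C}
\beta(C)=0,\qquad s_1(C)=\dots=s_n(C)=0.
\end{equation}

For each point $(f_i,g_i)$ of $\Gamma$, the sheaf $\OO_Y[f_i,g_i]\subset\Kb$ is a quotient of $\mc{A}$ whose cycle is the Galois orbit of that point. A suitable direct sum of these sheaves is an $\mc{A}$-module with cycle $\Gamma$. Resolve it on the left by modules $\mc{A}\otimes\mc{G}$, where the $\mc{G}$ are vector bundles on $Y$. Since $Y$ is smooth, the syzygy $\mc{M}$ reached after $2\dim Y$ steps is locally free over $\OO_Y$. As the number of steps is even, the cycle of $\mc{M}$ lies in $\Gamma+\Z C$.

Choose a line bundle $\mc{L}$ such that $\mc{M}\otimes\mc{L}$ is globally generated and such that some surjection $\OO_Y^{b+1}\to\mc{L}$ defines a closed embedding $Y\hookrightarrow X\times\PP^b$. Choose also an $\mc{A}$-linear surjection $\mc{A}^{a}\to\mc{M}\otimes\mc{L}$. With $k=a+b$, the direct sum of the two induced maps is a surjection
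\[
\rho\colon\mc{A}^{k+1}=\mc{A}^a\oplus\mc{A}^{b+1}\longrightarrow(\mc{M}\otimes\mc{L})\oplus(\mc{A}\otimes\mc{L}).
\]
The sequence $F,G$ is regular, so $J^i/J^{i+1}$ is free over $\mc{A}$, with basis the monomials of degree $i$ in $F$ and $G$. In particular, $J^k/J^{k+1}\cong\mc{A}^{k+1}$. Let $I$ be the ideal with
\[
J^{k+1}\subset I\subset J^k,\qquad I/J^{k+1}=\ker\rho.
\]
The algebra $\OO_Y[p,q]/I$ contains the target of $\rho$, with quotient $\OO_Y[p,q]/J^k$. It is therefore locally free over $\OO_Y$, of rank $N$ say, and its cycle $\Gamma'$ lies in $\Gamma+\Z C$. It defines a morphism $\psi\colon Y\to\Hilb^N\C^2$.

Put $\phi=\phi_{\Gamma'}$. The composite of $\psi$ with the Hilbert--Chow morphism agrees with $\phi\circ\pi$ at the generic point, and hence everywhere. By \eqref{eq:C}, we have $\phi^*\beta=\eta$ and $s_j(\Gamma')=h_j$ for $j\le n$. So $\phi$ is a closed embedding. Since $\phi\circ\pi$ is proper, so is $\psi$.

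A proper monomorphism is a closed embedding, so it remains to show that $\psi$ is injective on $S$-points for every scheme $S$. All the quotients above are flat over $Y$, so the construction commutes with base change. Let $y\in Y(S)$. The point $\psi(y)$ determines $\pi(y)$, because $\phi$ is an embedding. It therefore determines the polynomials $F$ and $G$ over $S$, and then the submodule $\ker\rho_y\subset\mc{A}_S^{k+1}$. The intersection of this submodule with $\OO_S^{b+1}\subset\mc{A}_S^{b+1}$ is the kernel of $\OO_S^{b+1}\to y^*\mc{L}$. Thus $\psi(y)$ determines the image of $y$ in $X\times\PP^b$, and hence $y$ itself.
\end{proof}

\subsection{The proof of Theorem \ref{thm:res}}\label{sec:respf}
Assume (a). Then $X$ is an affine symplectic singularity with exact symplectic form. Propositions \ref{prop:springer} and \ref{prop:hilb} give (b) and (c), together with the final assertions of the theorem.

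Conversely, assume (b) or (c). The partial Springer map, or the Hilbert--Chow morphism, restricts to a projective morphism $\mu$ from $Y$ to the affine variety $\NN_r$, or $S^N\C^2$. The form $\omega$ equals $d\mu^*\lambda$, or $d\mu^*\beta$, so it is exact. By functoriality, on a dense open subset of $Y$ it is pulled back from the smooth locus of $\mu(Y)$. As $\omega$ is non-degenerate, $\mu$ is generically finite onto its image. The Stein factorization of $\mu$ is then a projective birational morphism from $Y$ to a normal affine variety. This proves (a).

\section{The local structure of symplectic singularities}\label{sec:local}

\subsection{Local exactness}
The next lemma is well known; see \cite{Kaledin} for its formal version. We include the short proof.

\begin{lem}\label{lem:exact}
Every point of a symplectic singularity $(X,\omega)$ has an analytic neighborhood $U$ on which $\omega=d\eta$ for a holomorphic form $\eta\in\Omega^{[1]}(U)$.
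\end{lem}

\begin{proof}
Choose a resolution $\pi\colon\widetilde X\to X$ whose reduced fibre $D$ over the point is a simple normal crossings divisor. By Theorem \ref{thm:KS}(b), $\pi^*\omega$ restricts to zero on each component of $D$. The complex of holomorphic forms on $D$ modulo torsion resolves the constant sheaf \cite[Proposition 1.5]{Friedman}. So the class of $\pi^*\omega$ in $H^2(D,\C)$ vanishes. By proper base change, it vanishes in $H^2(\widetilde U,\C)$, where $\widetilde U=\pi^{-1}(U)$ for a sufficiently small Stein neighborhood $U$.

Let $\mc{Z}^p$ denote the sheaf of closed holomorphic $p$-forms on $\widetilde U$. The obstruction to writing $\pi^*\omega=d\eta$ is its image in $H^1(\widetilde U,\mc{Z}^1)$ under the connecting map of $0\to\mc{Z}^1\to\Omega^1\to\mc{Z}^2\to0$. Since $X$ has rational singularities, $H^1(\widetilde U,\OO)=0$. The sequence $0\to\C\to\OO\to\mc{Z}^1\to0$ then shows that $H^1(\widetilde U,\mc{Z}^1)$ injects into $H^2(\widetilde U,\C)$. The obstruction maps to the class of $\pi^*\omega$, so it vanishes.
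\end{proof}

\subsection{The proof of Theorem \ref{thm:local}}\label{sec:localpf}
Assume (a). To prove (b) and (c), we may suppose that $X=\Spec R$ is affine. Let $\eta_1,\dots,\eta_s$ generate the $R$-module $\Omega^{[1]}(X)$. They also generate the analytic sheaf of reflexive $1$-forms. By Lemma \ref{lem:exact}, near any point there are holomorphic functions $a_j$ such that
\begin{equation}\label{eq:localomega}
\omega=d\Big(\sum_ja_j\eta_j\Big)=\sum_j\left(da_j\wedge\eta_j+a_j\,d\eta_j\right).
\end{equation}

By Theorem \ref{thm:forms}(a), $\eta_j=\lambda(x_j)$ for nilpotent matrices $x_j$ over $R$. Let $x$ be the direct sum of the holomorphic matrices $a_jx_j$ and of the strictly triangular blocks in \eqref{eq:blocks}. It defines a locally closed holomorphic embedding into a nilpotent cone. On a dense open set it is triangularized by the direct sum of the matrices that triangularize the individual blocks. So \eqref{eq:lambda} gives $x^*\lambda=\sum_ja_j\eta_j$. This proves (b).

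Let $\mc{T}$ be the coherent sheaf of reflexive $2$-forms generated by the $d\eta_j$ and the $df\wedge\eta_j$ with $f\in R$. By \eqref{eq:localomega}, $\omega$ is a section of the analytification of $\mc{T}$. By faithful flatness, it is a section of $\mc{T}$. As $X$ is affine, $\omega$ is an $R$-linear combination of the given generators. By Theorem \ref{thm:forms}(c), there is a normal finite cover of $X$ on which all the $\eta_j$ are K\"ahler forms. On this cover $\omega$ is a K\"ahler form too. This proves (c).

If (b) holds, let $\widetilde X\to X$ be a resolution. Locally over $X$, it maps holomorphically to some $\NN_r$. By Theorem \ref{thm:KS}(b), the pull-back of $d\lambda$ is a holomorphic form extending $\omega$. So (a) holds.

Finally, assume (c). Let $\widetilde U\to U$ be a resolution, and let $\widetilde U'$ be the normalization of $\widetilde U$ in the function field of $U'$. Then $\widetilde U'$ maps to $U'$, so $\omega$ is regular on the smooth locus of $\widetilde U'$. At a general point of a prime divisor, the finite morphism $\widetilde U'\to\widetilde U$ is given in analytic coordinates by $(u_1,u_2,\dots)\mapsto(u_1^e,u_2,\dots)$. A form with a pole along the divisor still has a pole after pull-back by such a map. Hence $\omega$ has no pole on $\widetilde U$, and (a) holds.

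\end{document}
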